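\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[]{A proof of Stieltjes' conjecture\\on the zeros of Legendre polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zeros of the Legendre polynomial $P_n$ are the equilibrium positions of $n$ charges in an interval. In 1890, Stieltjes conjectured that the nonzero ones are all algebraically conjugate:
$$ P_{2m}(x) \quad \mbox{and} \quad P_{2m+1}(x)/x \quad \mbox{are irreducible over}~\Q.$$
We prove this for every $m \geq 1$. In particular, two different Legendre polynomials never have a common zero other than $0$. We also show that the Galois group is the full group of signed permutations, as conjectured by Cullinan and Hajir, and we extend the irreducibility to Jacobi polynomials of large degree $n$ with integer parameters $\alpha, \beta \geq 0$, $\alpha + \beta \leq n/20$. The proof compares the real and the $p$-adic electrostatic potentials at the zeros of a hypothetical factor.
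\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction.}
Stieltjes \cite{stieltjes} discovered in 1885 that the zeros $x_1, \dots, x_n$ of the Jacobi polynomial $P_n^{(\alpha,\beta)}$ behave like unit charges that repel each other logarithmically and are held in place by two charges at $\pm 1$. The balance of forces reads
$$ \sum_{k \neq i} \frac{2}{x_i - x_k} + \frac{\alpha+1}{x_i - 1} + \frac{\beta+1}{x_i+1} = 0 \qquad \mbox{for all}~1 \leq i \leq n. \eqno (\diamond)$$
Steinerberger \cite{stein} showed, for all equations of classical type at once, that such a system is equivalent to the differential equation for $\prod_i (x-x_i)$.

For rational $\alpha, \beta$, the system $(\diamond)$ has rational coefficients, so the Galois group of $\overline{\Q}$ permutes the charges. One would like to know whether it can tell them apart. For the Legendre polynomials $P_n = P_n^{(0,0)}$ this question is also due to Stieltjes. Write
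$$ m = \lfloor n/2 \rfloor, \qquad P_n^*(x) = \begin{cases} P_n(x) & \mbox{if}~n~\mbox{is even,} \\ P_n(x)/x & \mbox{if}~n~\mbox{is odd,} \end{cases}$$
so that $P_n^*$ is an even polynomial of degree $2m$. In an 1890 letter to Hermite \cite{letter}, he conjectured that $P_n^*$ is always irreducible over $\Q$.

Holt \cite{holt}, Ille \cite{ille} and Wahab \cite{wahab} proved this for various families of degrees, mostly those very close to a prime, to a prime power or to a small multiple of one; we refer to Cullinan \& Hajir \cite{ch} for an account. The corresponding questions for Laguerre and Hermite polynomials were answered by Schur (see \cite{schur}), and for Bessel polynomials by Filaseta \& Trifonov \cite{ft}. These results rest on congruences and Newton polygons. For $P_n^*$, such arguments produce one irreducible factor of almost full degree. The difficulty is to exclude a second, small factor.

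\subsection{Irreducibility.} Our main result is that the conjecture is true.

\begin{theorem} For every $n \geq 2$, the polynomial $P_n^*$ is irreducible over $\Q$. In particular, if $k \neq n$, then $P_k$ and $P_n$ have no common zero other than $0$.
\end{theorem}

The second statement follows from the first: a common nonzero zero forces $\deg P_k^* = \deg P_n^*$, hence $|k-n| = 1$, and consecutive orthogonal polynomials are coprime. It says that the equator is the only parallel of $\mathbb{S}^2$ on which two zonal spherical harmonics of different degrees can both vanish. This question arises in the work of Bourgain \& Rudnick \cite{br} on nodal sets.

The idea of the proof is as follows. Up to an additive constant, $-\log |P_n'(x_i)|$ is the potential that the other charges create at $x_i$. This makes sense for every absolute value on $\overline{\Q}$. Suppose that a small set of charges is the zero set of a rational factor. By the product formula, the real and $p$-adic potentials of these charges add up to zero. The interval is short, which forces the factor to have a large leading coefficient, and the balance can then only hold if its charges collide with other charges modulo many primes. However, the differential equation behind $(\diamond)$ allows very few collisions modulo primes $p > n/2$, and Gaussian quadrature limits what each remaining prime can contribute. The outcome is that a reducible $P_n^*$, $n \geq 11$, would satisfy
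$$ 2 \cdot 5^{(p-1)/2} \leq \Lambda_n := \prod_{\substack{q \leq n/2 \\ q~{\rm prime}}} q^{\lfloor \log_q n \rfloor}$$
for the largest prime $p \leq n$. The left side is roughly $e^{0.8n}$ and the right side is roughly $e^{0.5n}$. For example, if $n = 28$ and $p=23$, the inequality claims that $97656250 \leq 10810800$. It fails for every $n \geq 11$, and no computer is needed to see this.

\subsection{The Galois group.} The zeros of $P_n^*$ form $m$ pairs $\{x, -x\}$. Its Galois group is therefore contained in the group $(\Z/2\Z) \wr S_m$ of signed permutations. Cullinan \& Hajir \cite{ch} conjectured that there is no other restriction, and they gave theoretical and computational evidence for this under the assumption of Stieltjes' conjecture.

\begin{theorem} For every $n \geq 2$, the Galois group of $P_n^*$ over $\Q$ is the full group $(\Z/2\Z) \wr S_m$ of order $2^m m!$.
\end{theorem}

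Thus any polynomial relation with rational coefficients among the positive zeros of $P_n$ survives all permutations and all changes of sign. For instance, $1$ and the positive zeros are linearly independent over $\Q$. Another consequence is that the nonzero nodes of the $n$-point Gauss--Legendre quadrature rule can be written in radicals if and only if $n \leq 9$.

\subsection{Jacobi polynomials.} The argument does not depend on the symmetry of $P_n$. It applies to other charges at the endpoints, and these may grow linearly with $n$.

\begin{theorem} There is an absolute constant $n_0$ with the following property. If $n \geq n_0$ and $\alpha, \beta \geq 0$ are integers with $\alpha + \beta \leq n/20$, then $P_n^{(\alpha,\beta)}(x)$ is either irreducible over $\Q$ or the product of $x$ and an irreducible polynomial.
\end{theorem}

For large degrees, this covers the interior Fekete points of an interval ($\alpha = \beta = 1$), the Gauss--Radau nodes ($\alpha = 0$, $\beta = 1$) and the $k$-th derivative of $P_N$ for all $k \leq N/41$. We have not tried to optimize the constant $1/20$. Some hypotheses are needed: Chebyshev polynomials ($\alpha = \beta = \pm 1/2$) usually have several factors, and $P_2^{(3,3)}$ is a multiple of $9x^2 - 1$.

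\section{Proofs}
\subsection{Preliminaries.} The letters $p,q,r$ denote primes. For each $p$ we fix an embedding $\overline{\Q} \subset \overline{\Q}_p$ and write $v_p$ for the valuation with $v_p(p) = 1$. An algebraic number of valuation $\pm 1/k$ has degree at least $k$ over $\Q$.

Let $\vartheta$ and $\psi$ be Chebyshev's functions. We use the estimates of Rosser \& Schoenfeld \cite{rs},
\begin{equation} \label{rs}
\begin{gathered}
\vartheta(x) < 1.017x \quad \mbox{and} \quad \psi(x) - \vartheta(x) < 1.43 \sqrt{x} \qquad (x > 0), \\
\vartheta(x) > x\left(1 - \frac{1}{2 \log x}\right) \qquad (x \geq 563),
\end{gathered}
\end{equation}
and Nagura's theorem \cite{nagura} that $(x, 6x/5]$ contains a prime for every $x \geq 25$.

Let $\alpha, \beta \geq 0$ be integers; only $\alpha = \beta = 0$ is needed for Theorems 1 and 2. We move to the interval $[0,1]$ and set
$$ L(t) = L_n(t) = P_n^{(\alpha,\beta)}(1-2t), \qquad w(t) = t^{\alpha}(1-t)^{\beta}, \qquad M = n + \alpha + \beta.$$
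The following facts are in Szeg\H{o} \cite[Chapters 3, 4 and \S 15.3]{szego}. The polynomial $L$ has $n$ simple zeros in $(0,1)$, and it is orthogonal to all polynomials of lower degree with respect to $w$. It has integer coefficients,
\begin{equation} \label{coeff}
L(t) = \sum_{j=0}^{n} (-1)^j \binom{n+\alpha}{n-j} \binom{M+j}{j} t^j.
\end{equation}
Writing $[y^n]$ for the coefficient of $y^n$, Rodrigues' formula states
\begin{equation} \label{rod}
w(t) L_n(t) = [y^n]~(t+y)^{n+\alpha} (1-t-y)^{n+\beta}.
\end{equation}
The differential equation corresponding to $(\diamond)$ is
\begin{equation} \label{ode}
t(1-t) L'' + \left(\alpha + 1 - (\alpha+\beta+2)t\right) L' + n(M+1) L = 0.
\end{equation}
Finally, the weight of Gaussian quadrature at a zero $t$ of $L$ is
\begin{equation} \label{gauss}
\frac{1}{L'(t)}\int_0^1 \frac{L(s)}{s-t} w(s)\, ds = \frac{\kappa}{t(1-t) L'(t)^2}, \qquad \kappa = \binom{n+\alpha}{\alpha} \Big/ \binom{M}{\alpha}.
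\end{equation}
These weights are positive and their sum is $\int_0^1 w \leq 1$. In the Legendre case we have $M=n$, $\kappa = 1$, $L(0) = 1$ and $L(1) = \pm 1$.

The first two lemmas describe where the charges can collide modulo a large prime. For Legendre polynomials they are classical: the congruence is due to Schur, and the Newton polygons underlie \cite{holt, ille, wahab}. We include the short proofs.

\begin{lemma} \label{collide} Let $p > M/2$ be an odd prime that does not divide $L(0)$.
\begin{enumerate}
\item[(a)] If $p > n$, then $L$ has no multiple zero in $\overline{\F}_p \setminus \{0,1\}$.
\item[(b)] If $p \leq n$, then $L_n \equiv (1-2t)^p L_{n-p} \pmod p$, and $L$ has no multiple zero in $\overline{\F}_p \setminus \{0,1/2,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof} Suppose that a nonzero polynomial over $\F_p$ solves an equation of the form \eqref{ode} and has a zero $a \notin \{0,1\}$ of multiplicity $k \geq 2$. The coefficient of $(t-a)^{k-2}$ in the equation shows that $p \mid k(k-1)$, so $k \geq p$. This is impossible if the degree is less than $p$, which proves (a).

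For (b), let $j = n-p$, so that $j + \alpha + \beta < p$. By \eqref{rod},
$$ w L_n \equiv [y^{p+j}] \left( t^p(1-t^p) + (1-2t^p) y^p - y^{2p} \right) (t+y)^{j+\alpha} (1-t-y)^{j+\beta} \pmod p.$$
Since $2j + \alpha + \beta < p + j < 2p$, only the middle term contributes, and it gives $(1-2t)^p w L_j$. The reduction of $L_j$ is nonzero and has degree less than $p$, so the first paragraph applies to it.
\end{proof}

\begin{lemma} \label{newton} \leavevmode
\begin{enumerate}
\item[(a)] Let $M < p \leq M+n$ and $k = M+n+1-p$. Then exactly $k$ zeros of $L$ have negative $p$-adic valuation, and each has valuation $-1/k$.
\item[(b)] Let $p$ be odd with $n/2 < p \leq n$. Put $k = p+1$ if $n$ is even and $k = p-1$ if $n$ is odd. Then exactly $k$ zeros of $P_n^*$ have positive $p$-adic valuation, and each has valuation $1/k$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) The coefficient of $t^j$ in \eqref{coeff} has valuation $0$ for $j \leq n-k$ and valuation $1$ for $n-k < j \leq n$. The claim is read off from the Newton polygon.

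(b) The coefficients of $P_n^*$ lie in $\Z[1/2]$, and Lemma \ref{collide} gives $P_n^* \equiv x^k P_{n-p}^* \pmod p$. The formula
$$ |P_n^*(0)| = \frac{n!}{4^m (m!)^2}$$
shows that $v_p(P_n^*(0)) = 1$. Applied in degree $n-p<p$, it shows that $v_p(P_{n-p}^*(0)) = 0$. The only descending side of the Newton polygon therefore joins $(0,1)$ to $(k,0)$.
\end{proof}

The next lemma bounds the potential at a zero at every place, including the places where the zero is not integral. Controlling an integral of a Legendre polynomial by a least common multiple is familiar from irrationality proofs \cite{ar, beukers}; here we apply this device at a zero of the polynomial. For a zero $t$ of $L$, let
$$ e_p(t) = v_p(L'(t)) + (n-1) \max\{0, -v_p(t)\}.$$

\begin{lemma} \label{potential} Every zero $t$ of $L$ satisfies $|L'(t)| \geq 2 \sqrt{\kappa}$ and, for every prime $p$,
$$ e_p(t) \leq v_p(\kappa) + \begin{cases} \lfloor \log_p M \rfloor & \mbox{if}~v_p(t) \geq 0, \\ \lfloor \log_p (M+n) \rfloor & \mbox{if}~v_p(t) < 0. \end{cases}$$
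\end{lemma}

\begin{proof} The first claim holds because the weight \eqref{gauss} is at most $1$ and $t(1-t) \leq 1/4$. For the second, write \eqref{gauss} as
\begin{equation} \label{id}
t(1-t) L'(t) I = \kappa, \qquad \mbox{where} \quad I = \int_0^1 \frac{L(s)}{s-t} w(s)\, ds.
\end{equation}
If a polynomial of degree less than $D$ has coefficients of nonnegative valuation, then its integral over $[0,1]$ has valuation at least $-\lfloor \log_p D \rfloor$.

Let $v_p(t) \geq 0$. The integrand of $I$ is such a polynomial with $D = M$. Since $v_p(t(1-t)) \geq 0$, the claim follows from \eqref{id}.

Let $v_p(t) < 0$. Since $L$ is orthogonal to $(s^n - t^n)/(s-t)$, we have
$$ t^{n+1} I = t\int_0^1 s^n \frac{L(s)}{s-t} w(s)\, ds = - \int_0^1 s^n \frac{L(s)}{1 - s/t} w(s)\, ds.$$
The quotient $L(s)/(1-s/t)$ is a polynomial of degree $n-1$. Expanding the geometric series shows that its coefficients have nonnegative valuation. Therefore $v_p(t^{n+1} I) \geq -\lfloor \log_p (M+n) \rfloor$. Now $v_p(t(1-t)) = 2 v_p(t)$, so \eqref{id} gives
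$$ e_p(t) = v_p(L'(t)) - (n-1) v_p(t) = v_p(\kappa) - v_p(t^{n+1} I),$$
and the claim follows.
\end{proof}

Let $g \in \Z[t]$ be a primitive factor of $L$ with $g(1/2) \neq 0$. We denote its degree by $d \geq 1$, its leading coefficient by $A > 0$ and its zeros by $t_1, \dots, t_d$. The resultant
$$ R = A^{n-1} \prod_{i=1}^{d} L'(t_i)$$
of $g$ and $L'$ is a nonzero integer. Gauss' lemma gives $v_p(A) = \sum_i \max\{0, -v_p(t_i)\}$. In particular, all $t_i$ have nonnegative valuation when $p \nmid A$. Together with Lemma \ref{potential}, we obtain
\begin{equation} \label{R}
|R| \geq A^{n-1} (2 \sqrt{\kappa})^d \qquad \mbox{and} \qquad v_p(R) = \sum_{i=1}^{d} e_p(t_i).
\end{equation}
The last ingredient is a standard estimate from the integer Chebyshev problem (see \cite[Chapter 10]{mont}).

\begin{lemma} \label{lead} We have $A \geq 5^{d/2}$.
\end{lemma}

\begin{proof} Let $0 \leq t \leq 1$ and $u = t(1-t)$. Then $u^4 (1-2t)^2 = u^4(1-4u) \leq 5^{-5}$, the maximum being attained at $u = 1/5$. Since $g(0)$, $g(1)$ and $2^d g(1/2)$ are nonzero integers,
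\[ 1 \leq g(0)^2 g(1)^2\, |2^d g(1/2)| = A^5 \prod_{i=1}^{d} t_i^2 (1-t_i)^2 |1-2t_i| \leq A^5\, 5^{-5d/2}. \qedhere \]
\end{proof}

\subsection{Proof of Theorem 1.}
\begin{proof} Let $\alpha = \beta = 0$. For $n \leq 10$, Lemma \ref{newton} already provides a zero of degree $2m$. We use part (a) with $p = 3,5,5,7,7,11,11$ for $n = 2,3,4,5,6,9,10$, respectively, and part (b) with $p = 7$ for $n = 7,8$.

Let $n \geq 11$. We first show that there is a prime $p$ with
\begin{equation} \label{prime}
\frac{n}{2} + 1 \leq p \leq n \qquad \mbox{and} \qquad 2 \cdot 5^{(p-1)/2} > \Lambda_n.
\end{equation}
For $n \geq 81$, Nagura's theorem gives a prime $5n/6 < p \leq n$. By \eqref{rs},
\begin{align*}
\log \Lambda_n \leq \vartheta(n/2) + \psi(n) - \vartheta(n) &< 0.509 n + 1.43 \sqrt{n} \\
&< 0.67n - 0.12 < \log\big(2 \cdot 5^{(p-1)/2}\big).
\end{align*}
Since $\Lambda_n$ is nondecreasing, the remaining degrees are covered by the following table.
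$$ \begin{array}{c|c|l|l}
n & p & 2 \cdot 5^{(p-1)/2} & \mbox{largest value of}~\Lambda_n \\ \hline
11\mbox{--}18 & 11 & 6250 & \Lambda_{18} = 16 \cdot 9 \cdot 5 \cdot 7 = 5040 \\
19\mbox{--}22 & 19 & > 3 \cdot 10^{6} & \Lambda_{22} = 11 \cdot \Lambda_{18} = 55440 \\
23\mbox{--}30 & 23 & > 9 \cdot 10^{7} & \Lambda_{30} = 3 \cdot 5 \cdot 13 \cdot \Lambda_{22} = 10810800 \\
31\mbox{--}42 & 31 & > 6 \cdot 10^{10} & \Lambda_{42} = 2 \cdot 17 \cdot 19 \cdot \Lambda_{30} < 7 \cdot 10^{9} \\
43\mbox{--}60 & 43 & > 9 \cdot 10^{14} & \Lambda_{60} = 7 \cdot 23 \cdot 29 \cdot \Lambda_{42} < 4 \cdot 10^{13} \\
61\mbox{--}80 & 61 & > 10^{21} & \Lambda_{80} = 2 \cdot 31 \cdot 37 \cdot \Lambda_{60} < 10^{17}
\end{array}$$

Fix $p$ as in \eqref{prime} and suppose that $P_n^*$ is reducible. By Lemma \ref{newton}(b), it has an irreducible factor of degree at least $p+1$ if $n$ is even, and at least $p-1$ if $n$ is odd. In both cases the complementary factor has degree
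$$ 1 \leq d \leq n - p \leq \frac{n}{2} - 1.$$
Substituting $x = 1-2t$ in this complementary factor and normalizing, we obtain a primitive factor $g$ of $L$ with $g(1/2) \neq 0$. We claim that
\begin{equation} \label{claim}
e_q(t_i) \leq v_q(A \Lambda_n) \qquad \mbox{for every prime}~q~\mbox{and all}~1 \leq i \leq d.
\end{equation}
There are four cases.
\begin{enumerate}
\item If $q \leq n/2$ and $q \nmid A$, then $v_q(t_i) \geq 0$, and Lemma \ref{potential} gives $e_q(t_i) \leq \lfloor \log_q n \rfloor = v_q(\Lambda_n)$.
\item If $q \leq n/2$ and $q \mid A$, then Lemma \ref{potential} gives $e_q(t_i) \leq \lfloor \log_q 2n \rfloor \leq v_q(\Lambda_n) + 1$.
\item If $q > n/2$ and $q \mid A$, then $q^2 > 2n$, and Lemma \ref{potential} gives $e_q(t_i) \leq 1$.
\item If $q > n/2$ and $q \nmid A$, then $t_i$ reduces to a zero of $L$ in $\overline{\F}_q$. This zero is neither $0$ nor $1$, since $L(0) = 1$ and $L(1) = \pm 1$. If $q \leq n$, it is not $1/2$ either. Indeed, $1 - 2t_i$ would otherwise be a zero of $P_n^*$ of positive valuation, and by Lemma \ref{newton}(b) its degree would be at least $q - 1 > n/2 - 1 \geq d$. By Lemma \ref{collide}, the reduction of $t_i$ is a simple zero, so $e_q(t_i) = 0$.
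\end{enumerate}
This proves \eqref{claim}. By \eqref{R}, the integer $R$ divides $(A \Lambda_n)^d$, and
$$ 2^d A^{n-1} \leq |R| \leq A^d \Lambda_n^d.$$
Lemma \ref{lead} and $n - 1 - d \geq p-1$ now imply
$$ \Lambda_n \geq 2 A^{(n-1-d)/d} \geq 2 \cdot 5^{(n-1-d)/2} \geq 2 \cdot 5^{(p-1)/2},$$
which contradicts \eqref{prime}.
\end{proof}

\subsection{Proof of Theorem 2.}
We follow the strategy, used by Schur \cite{schur} and in \cite{ch}, of obtaining permutations from ramified primes. Two further results are needed.
\begin{itemize}
\item A primitive subgroup of $S_m$ contains $A_m$ if it contains a cycle of length $2$ or $3$ (Jordan), or a cycle of length $\ell$ with $2 \leq \ell \leq m-3$ (Jones \cite{jones}).
\item For $n \geq 118$, the interval $(n, 4n/3]$ contains primes in each of the classes $1,5,7,11$ modulo $12$ (Molsen \cite{molsen}).
\end{itemize}

\begin{proof} Let $G$ be the Galois group and let $\overline{G} \subseteq S_m$ be its action on the pairs $\{x,-x\}$. Both groups are transitive by Theorem 1. This settles $n = 2,3$, so let $n \geq 4$.

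\textit{Cycles.} Let $n < p < 2n$ and write $2n+1-p = 2\ell$. By Lemma \ref{newton}(a), exactly $2\ell$ zeros of $L$ have negative valuation, namely $-1/(2\ell)$. They are the zeros of one irreducible polynomial over the maximal unramified extension $\Q_p^{\rm ur}$ of $\Q_p$. Since $2\ell < p$, each of them generates a tame, and therefore cyclic, extension of $\Q_p^{\rm ur}$ of degree $2 \ell$. The other zeros are simple modulo $p$ by Lemma \ref{collide}(a), so they lie in $\Q_p^{\rm ur}$ by Hensel's lemma. Hence $G$ contains a cycle $\sigma$ of length $2\ell$.

The support of $\sigma$ is invariant under $t \mapsto 1-t$, that is, under $x \mapsto -x$. This involution commutes with $\sigma$ and has no fixed point on the support, so it agrees there with $\sigma^{\ell}$. Thus, for every $\ell$ in
$$ \mathcal{C}_n = \left\{ (2n+1-p)/2 : n < p < 2n \right\},$$
the group $\overline{G}$ contains a cycle of length $\ell$, and $G$ contains an element that changes the signs in exactly $\ell$ pairs and fixes all other zeros.

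\textit{A criterion.} We show that the theorem holds for $n$ provided that
\begin{enumerate}
\item[(i)] for every divisor $b$ of $m$ with $1 < b < m$, some $\ell \in \mathcal{C}_n$ satisfies $\ell > b$ and $b \nmid \ell$;
\item[(ii)] some $\ell \in \mathcal{C}_n$ satisfies $2 \leq \ell \leq \max\{3, m-3\}$;
\item[(iii)] $\mathcal{C}_n$ contains an even and an odd number.
\end{enumerate}
If a cycle preserves a system of blocks, then its support is contained in one block or is a union of blocks. So (i) implies that $\overline{G}$ is primitive. By (ii) it contains $A_m$, and a cycle of even length gives $\overline{G} = S_m$. The kernel of $G \rightarrow S_m$ is then an $S_m$-invariant subspace of $\F_2^m$. By (iii), it contains a vector whose weight is strictly between $0$ and $m$. Adding to this vector its image under a suitable transposition gives a vector of weight $2$, so the kernel contains all vectors of even weight. It also contains a vector of odd weight, and therefore equals $\F_2^m$.

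\textit{The case $n \geq 21$.} Nagura's theorem gives a prime in $(3n/2, 9n/5]$, and the corresponding $\ell$ satisfies $2 \leq \ell < n/4 + 1/2 \leq m-3$. This is (ii). Primes in $J = (n, 3n/2]$ give values $\ell > m/2$. For (i) and (iii), it therefore suffices to show that there is no prime $r$ such that all primes in $J$ are congruent to each other modulo $2r$.

For $21 \leq n < 400$, this holds because $J$ contains twin primes $p, p+2$ with
$$ p \in \{29, 41, 59, 71, 101, 149, 197, 281, 419\}.$$
Let $n \geq 400$. Molsen's theorem excludes $r = 2$ and $r = 3$. Suppose that $r \geq 5$ and that all primes in $J$ lie in one class modulo $2r$. Let $a_1, \dots, a_k$ be all the integers of $J$ in this class, so that $1 \leq k \leq n/20 + 1 \leq 0.0525n$. As they are consecutive terms of a progression with difference $2r$, their product is divisible by the part of $k!$ that is coprime to $2r$. This part has no prime factor in $J$, and it is at least $k!/(2 r^{1/(r-1)})^k \geq k!/3^k$. Hence
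$$ \prod_{p \in J} p \leq \frac{3^k a_1 \cdots a_k}{k!} \leq \left( \frac{9en}{2k} \right)^k \leq e^{0.29n}.$$
On the other hand, \eqref{rs} gives $\vartheta(3n/2) - \vartheta(n) > 1.38n - 1.017n > 0.36n$, a contradiction.

\textit{The case $4 \leq n \leq 20$.} For $n \neq 5,6$, conditions (i)--(iii) can be read off from the following table.
$$ \begin{array}{c|l||c|l||c|l}
n & \mathcal{C}_n & n & \mathcal{C}_n & n & \mathcal{C}_n \\ \hline
4 & 1,2 & 11 & 2,3,5 & 16 & 1,2,5,7,8 \\
7 & 1,2 & 12 & 1,3,4,6 & 17 & 2,3,6,8 \\
8 & 2,3 & 13 & 2,4,5 & 18 & 3,4,7,9 \\
9 & 1,3,4 & 14 & 3,5,6 & 19 & 1,4,5,8 \\
10 & 1,2,4,5 & 15 & 1,4,6,7 & 20 & 2,5,6,9
\end{array}$$
For $n = 5$ we have $2 \in \mathcal{C}_5$, so $G$ contains a $4$-cycle. The splitting field of $8 P_5^* = 63x^4 - 70x^2 + 15$ contains both $\sqrt{70}$ and $\sqrt{105}$. Thus $G$ is not cyclic, and it has order $8$. For $n=6$, the squares of the zeros solve $231y^3 - 315y^2 + 105y - 5 = 0$. The discriminant $2^9\, 3^4\, 5^2\, 7^2$ of this cubic is not a square, so $\overline{G} = S_3$. Since $1 \in \mathcal{C}_6$, the kernel is $\F_2^3$.
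\end{proof}

\subsection{Proof of Theorem 3.}
\begin{proof} Replacing $x$ by $-x$ if necessary, we may assume $\alpha \leq \beta$. Then $\alpha \leq n/40$ and $M \leq 1.05n$. All error terms below are uniform in $\alpha$ and $\beta$.

By the prime number theorem, there is a prime $p > M$ with $p - M = o(n)$. By Lemma \ref{newton}(a), $L$ has an irreducible factor of degree $n - o(n)$. If the conclusion fails, then $L$ also has a primitive factor $g$ with $g(1/2) \neq 0$ and degree $1 \leq d = o(n)$. We set
$$ E = |A\, g(0)\, g(1)\, 2^d g(1/2)|, \qquad B = L(0) = \binom{n+\alpha}{\alpha}, \qquad \Lambda = \prod_{q \leq M/2} q^{\lfloor \log_q 2M \rfloor}.$$
The number $E$ is a positive integer, and $E \leq A^4$ because all $t_i$ lie in $(0,1)$. We claim that
$$ e_q(t_i) \leq v_q(B^2 E \Lambda) \qquad \mbox{for every prime}~q~\mbox{and all}~1 \leq i \leq d.$$
Since $v_q(\kappa) \leq v_q(B)$, this follows from Lemma \ref{potential} when $q \leq M/2$. Let $q > M/2$; for large $n$, such a prime is odd and satisfies $q^2 > 2M$. If $q \mid BE$, then Lemma \ref{potential} gives $e_q(t_i) \leq v_q(B) + 1 \leq v_q(B^2E)$. If $q \nmid BE$, then $t_i$ reduces to an element of $\overline{\F}_q \setminus \{0, 1/2, 1\}$. By Lemma \ref{collide} this is a simple zero of $L$, so $e_q(t_i) = 0$. This proves the claim.

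It now follows from \eqref{R} that $A^{n-1} \kappa^{d/2} \leq (B^2 A^4 \Lambda)^d$. For large $n$ we have $n - 1 - 4d > 0$. Lemma \ref{lead} and $B \leq \binom{M}{\alpha}$ then give
\begin{equation} \label{final}
5^{(n-1-4d)/2} \leq \frac{B^2 \Lambda}{\sqrt{\kappa}} \leq \binom{M}{\alpha}^2 \Lambda.
\end{equation}
The bound $\binom{M}{\alpha} \leq (eM/\alpha)^{\alpha}$ and the prime number theorem yield
\begin{align*}
\log \binom{M}{\alpha} &\leq \frac{n}{40} \log (42e) < 0.119n, \\
\log \Lambda &\leq \vartheta(M/2) + \psi(2M) - \vartheta(2M) \leq 0.525n + o(n).
\end{align*}
The logarithm of the right side of \eqref{final} is therefore at most $0.763n + o(n)$. The logarithm of the left side is at least $0.804n - o(n)$. This is impossible for large $n$.
\end{proof}

\end{document}
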